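\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cR{\mathcal R}
\def\cL{\mathcal L}\def\bH{\mathbf H}\def\bF{\mathbf F}\def\bK{\mathbf K}
\def\fs{\mathfrak s}\def\fa{\mathfrak a}\def\fm{\mathfrak m}
\def\e{\epsilon}\def\q{/\!/}\def\aff{\mathrm{aff}}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Extended quotients and geometric equivalence]
{Extended quotients and geometric equivalence for Hecke algebras
with unequal parameters}
\author{Claude}
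\date{Autonomous unpublished manuscript}

\begin{abstract}
Aubert, Baum and Plymen put Bernstein components in the principal series
of a split $p$-adic group in bijection with extended quotients. We lift
their theorem to a geometric equivalence of algebras, and extend it far
outside the principal series.

We prove that an affine Hecke algebra with arbitrary positive parameters,
extended by a twisted group algebra, is geometrically equivalent to its
specialization at $q=1$. This applies to the principal series of every
quasi-split group, and to every Bernstein block of a tame group when $p$
is not too small. Lusztig's conjectures P1--P15 are not used.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cG$ be a connected reductive $p$-adic group and $\fs$ an inertial
class, with Bernstein torus $T^\fs$ and finite group $W^\fs$. The
conjecture of Aubert, Baum and Plymen \cite{ABP1} compares the block of
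$\fs$ with an extended quotient. Theorem~10.1 of \cite{ABP} gives a
bijection
\begin{equation}\label{bij}
(T^\fs\q W^\fs)_2=\Irr(\cO(T^\fs)\rtimes W^\fs)
\longrightarrow\Irr(\cG)^\fs
\end{equation}
when $\cG$ is split with connected centre, $\fs$ is in the principal
series and $p$ is not too small. That paper also lists a stronger level of
the conjecture, \emph{geometric equivalence}, later called stratified
equivalence. There one asks for a chain of algebra morphisms and
deformations of the central action joining the two algebras (see \S2).
Such a chain induces both a bijection of spectra and an isomorphism in
periodic cyclic homology \cite{BN}.

We work at this stronger level, with the algebras
\begin{equation}\label{alg}
\cH(q)=H(W_\aff,q)\rtimes\CC[\Omega,\natural].
\end{equation}
Here $W_\aff$ is an affine Weyl group, possibly reducible or trivial, and
$q$ is any parameter function with positive real values. The finitely
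generated group $\Omega$ acts by diagram automorphisms preserving $q$, and
it has an abelian subgroup of finite index on which the $2$-cocycle
$\natural$ is a coboundary. Writing $\asymp$ for geometric equivalence, we
prove in Theorem~\ref{main} that
\[
\cH(q)\asymp\cH(1)=\CC[W_\aff\rtimes\Omega,\natural].
\]
It follows that the Hecke algebra of any principal series block of any
quasi-split group is geometrically equivalent to
$\cO(T^\fs)\rtimes W^\fs$, with no condition on $p$ or on the centre.
Theorem~\ref{padic} also treats all depth-zero blocks, all blocks of
symplectic and special orthogonal groups, and all blocks of tame groups
when $p$ is odd and prime to the order of the Weyl group.

The bijection \eqref{bij} itself is by now known in great generality. It
was extended to disconnected centres in \cite{ABPS1}, to quasi-split groups
in \cite{S4}, and in twisted form to all blocks in \cite{S3}. Much less was
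known about geometric equivalence. It holds for equal parameters
\cite{BN,ABPS3} and for inner forms of $\GL_n$ and $\mathrm{SL}_n$
\cite{ABPS2}. These proofs, like \cite{ABPS1}, pass through Lusztig's
asymptotic ring. For unequal parameters that ring depends on the
conjectures P1--P15 of \cite{L2}. They are known in Lusztig's quasi-split
case and in rank two, but remain open in general, see \cite{DP}. Geometric
equivalence for all positive parameters is discussed as a conjecture in
\cite[Chapter~5]{S1}, and we know of no earlier proof, for instance in type
$\widetilde C_n$ with three independent parameters.

We replace the asymptotic ring by an algebra $J$ built from standard
modules. The idea of defining such an algebra by regularity on positive
chambers is due to Braverman and Kazhdan \cite{BK}; see also
\cite{BKK,Da}. We use the parameter scaling of Opdam and Solleveld
\cite{Op,S1}, and Solleveld's triangularity theorem \cite{S2}. The
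difficulty is that the resulting map from the Hecke algebra to $J$ may have
poles at $q=1$. We remove them by passing to a high syzygy, at the price of
adding copies of the principal series (\S6). The new map no longer
preserves the spectrum, but we factor it, one stratum at a time, into maps
which do so with respect to filtrations (\S3). These two steps are the new
ingredients.

We do not treat blocks whose Hecke algebra is not known to have the form
\eqref{alg}. Nor do we compare with the coordinate ring of the extended
quotient of the first kind. In \S9 we show that the passage between the two
kinds cannot always be made continuous.

\section{Geometric equivalence}

Let $X$ be a complex affine variety and $k=\cO(X)$. A $k$-algebra, not
necessarily unital, is of \emph{finite type} if it is a finitely generated
$k$-module. Each simple module lies over a point of $X$. Composition
factors with zero action are always ignored. A morphism $A\to B$ is
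\emph{spectrum preserving} if each simple $B$-module has just one
isomorphism class of composition factors over $A$, and this defines a
bijection $\Irr B\to\Irr A$. Following \cite{ABPS3}, $\asymp$ is the
equivalence relation generated by two moves:
\begin{enumerate}
\item a morphism which respects finite filtrations by $k$-ideals and is
spectrum preserving on the subquotients;
\item a \emph{variation}: for $A$ unital and
$\Psi\colon k\to Z(A)[\zeta^{\pm1}]$ with all specializations of finite
type, the passage from one value of $\zeta\in\CC^\times$ to another.
\end{enumerate}
Morita equivalent unital $k$-algebras are geometrically equivalent, through
the corner embeddings into the linking algebra.

For $f\colon A\to B$ and $x\in X$, let $D_x(f)$ be the matrix of
multiplicities $[E:L]$, where $E\in\Irr B$ and $L\in\Irr A$ lie over $x$.

\begin{defn}
The morphism $f$ is \emph{unitriangular} if every $D_x(f)$ is square and
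becomes unitriangular after reordering its rows and its columns.
\end{defn}

The diagonal then defines a bijection $E\mapsto L_E$. It is independent of
the orderings, since only one term of the determinant is non-zero. Draw an
arrow $E\to E'$ if $E'\ne E$ and $[E:L_{E'}]\neq0$. The \emph{height} of
$E$, and of $L_E$, is the length of the longest path ending at $E$. All
factors of $E$ other than $L_E$ have greater height.

\begin{lem}\label{filt}
A unitriangular morphism is a move of type {\rm(1)}.
\end{lem}
\begin{proof}
We use noetherian induction on the support $S_0$ of $A\oplus B$. Over a
finite extension of the function field of a component of $S_0$, both
algebras split modulo their radicals. Spread out their simple modules and
composition series. We obtain $h\in k$, with $S=S_0\cap\{h\ne0\}$
non-empty, and finitely many families of modules on a finite \'etale cover
of $S$. At each point their fibres list the simple modules without
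repetition, and the multiplicity matrix is constant. So the height is
constant on each family, and the modules of height $>n$ form closed subsets
of $\Irr(hA)$ and $\Irr(hB)$.

For $n\ge-1$ let $I'_n\subset hB$ be the annihilator of the simple modules
of height $>n$ over $S$, and put $I_n=hA\cap f^{-1}(I'_n)$. The factors of
those modules are exactly the simple $hA$-modules of height $>n$. Hence
$I_n$ lies between the annihilator of the latter and a power of that
annihilator. Thus $\Irr I_n$ and $\Irr I'_n$ consist of the modules of
height $\le n$, and $I_n/I_{n-1}\to I'_n/I'_{n-1}$ is spectrum preserving.
The ideals $I_{-1},I'_{-1}$ have empty spectrum, and $I_n=hA$, $I'_n=hB$
for large $n$. Induction applies to $A/hA\to B/hB$.
\end{proof}

\begin{lem}\label{cross}
Tensor products of unitriangular morphisms are unitriangular. Let
$f\colon A\to B$ be unitriangular and equivariant for a group $\Omega$
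acting through a finite quotient. If
$A\rtimes\CC[\Omega,\natural]\to B\rtimes\CC[\Omega,\natural]$ is a
morphism of finite type algebras, then it is unitriangular.
\end{lem}
\begin{proof}
In the first assertion the matrices are Kronecker products. For the second
we use the multiplicity one argument of \cite[\S9]{ABP}. The bijection
$E\mapsto L_E$ is equivariant and the height is invariant. The stabilizer
$\Omega_E$ acts projectively on $E$, preserving its radical filtration over
$A$. The $L_E$-isotypic part of the associated graded module is $L_E$
itself, so $\Omega_E$ acts on $L_E$ with the same cocycle. By Clifford
theory, the simple modules of the two crossed products are
$\Ind_{\Omega_E}^\Omega(E\otimes\rho)$ and
$\Ind_{\Omega_E}^\Omega(L_E\otimes\rho)$, for the same pairs $(E,\rho)$.
The first contains the second once. Its other factors lie over $A$-modules
of greater height.
\end{proof}

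\section{Factoring a morphism}

Let a finite group $\Delta$ act compatibly on $k$, $A$ and $B$, and let
$f\colon A\to B$ be equivariant. For an affine locally closed subvariety
$S\subset X$, write $A_S=A\otimes_k\cO(S)$. We say that $f$ \emph{factors
over} a $\Delta$-stable $S$ if $A_S\to B_S$ is a composite
\[
A_S\to C_1\subset\dots\subset C_r=B_S
\]
of unitriangular morphisms, the $C_i$ being $\Delta$-stable
$\cO(S)$-subalgebras.

\begin{lem}\label{factor}
Suppose that every non-empty closed $\Delta$-stable $S_0\subset X$ has a
non-empty open subset $S$ over which $f$ factors. Then $f$ is a composite
of equivariant unitriangular morphisms.
\end{lem}
\begin{proof}
We begin with a remark. Let $\fa$ be an ideal of $k$, and $N$ a
$k$-subalgebra of $\fa C$ for some finite type algebra $C$. By Artin--Rees,
$N^m\subset N\cap\fa^mC\subset\fa N$ for large $m$. So $N$ has no simple
modules over the zero set of $\fa$.

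For $S_0$ with ideal $\fa$, put $A[S_0]=B\times_{B/\fa B}A/\fa A$. Then
$A[X]=A$ and $A[\emptyset]=B$. Let $S_1=S_0\setminus S$, with ideal
$\fa_1$. By noetherian induction it suffices to factor $A[S_0]\to A[S_1]$.
Let $B_i$ consist of the $(b,a)\in A[S_1]$ such that the image of $b$ in
$B_S$ lies in $C_i$. We get
\[
A[S_0]\to B_1\subset\dots\subset B_r=A[S_1].
\]
Outside $S_0$, all these algebras localize to $B$. They all map onto
$A/\fa_1A$, with kernels contained in $\fa_1(B\times A/\fa A)$ or in
$\fa_1B$. By the remark, the matrices over $S_1$ are identity matrices.
Near a point of $S$, the algebras map onto $A_S,C_1,\dots,C_r$ with kernel
$\fa B$. By the remark again, the matrices over $S$ are those of the given
factorization.
\end{proof}

The next lemma is needed only in type $F_4$. Its first step is a form of
local strong factorization for toric maps, due to Karu \cite{Ka}.

\begin{lem}\label{point}
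Let $\Delta=1$ and $x\in X$. Assume the hypothesis of Lemma~\ref{factor}
for all $S_0\ne\{x\}$, with $x\notin S$. Assume also that $A$ has
semisimple image in $B/\fm_xB$ and that $D=D_x(f)\in\GL_n(\ZZ)$. Then $A$
and $B$ are joined by a zigzag of unitriangular morphisms.
\end{lem}
\begin{proof}
We claim that two bases of $\ZZ^n$ whose open cones meet can be made equal,
up to order, by moves $b_i\mapsto b_i+b_j$. This is clear for $n=1$. Take a
primitive $v\in\ZZ^n$ in both open cones, and a real vector $w$ on no
rational hyperplane. If $v$ has two positive coordinates $i,j$ in a basis,
one of the two moves on $\{i,j\}$ keeps $v+\eta w$ in the open cone for
small $\eta>0$. This move lowers the sum of the coordinates of $v$. We can
therefore arrange that $v$ belongs to both bases. Modulo $v$, both open
cones contain $w$, so by induction we can make the bases agree modulo $v$.
Adding multiples of $v$ proves the claim.

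Apply it to the standard basis and the columns of $D$. We get a matrix $U$
such that $U$ and $DU$ are both products of permutation matrices and
matrices $1+e_{ij}$.

Next, consider a morphism of finite dimensional algebras with semisimple
image, whose matrix is a product $V_1V_2$ of invertible non-negative
integer matrices. Put the image inside a Wedderburn complement
$\prod_E\End E$ and set $N_j=\bigoplus_LL^{V_2(j,L)}$. Each $E$ is
$\bigoplus_jN_j^{V_1(E,j)}$ plus a summand with zero action. So the
morphism factors through $\prod_j\End N_j$, with matrices $V_2$ and $V_1$.

Let $\bar A$ be the largest semisimple quotient of $A/\fm_xA$. For large
$m$, embed $\CC^n$ in $\Mat_m(\bar A)$ with matrix $U$, and let
$A''\subset\Mat_m(A)$ be its preimage. Outside $x$ it agrees with
$\Mat_m(A)$, and over $x$ its simple modules are those of $\CC^n$, by the
remark in the previous proof. Consider
\[
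A\to\Mat_m(A)\leftarrow A''\to\Mat_m(B)\leftarrow B .
\]
The outer arrows are corner embeddings. The second is factored by the
preimages of a chain of subalgebras realizing the factorization of $U$. The
third has matrix $DU$ at $x$, so it factors over $\{x\}$ and
Lemma~\ref{factor} applies.
\end{proof}

\section{Standard modules}

In \S\S4--6 the group $W_\aff=\ZZ\Phi\rtimes W$ is irreducible, and
$q(s)>1$ for all $s$. Let $\Lambda$ be the lattice of translations which
normalize $W_\aff$ and preserve $q$. It is the weight lattice of $\Phi$,
except in type $\widetilde C_n$ ($n\geq1$) with different parameters at the
two ends. In that case $\Lambda=\ZZ^n$ is the weight lattice of the dual
root system. Put
\[
T=\Hom(\Lambda,\CC^\times),\qquad X=T/W,\qquad k=\cO(X).
\]
In both cases $\cO(T)$ is free over $k$, and each stabilizer $W_t$ is
generated by reflections \cite{St}.

Let $H_\e$ be the Hecke algebra of $\Lambda\rtimes W$ with parameters
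$q^\e$. Its centre is $k$, and $H_0=\cO(T)\rtimes W$. Let $\cR$ be the ring
of complex valued functions analytic near $[0,1]$. It is a principal ideal
domain whose maximal ideals are the points of $[0,1]$. The $H_\e$ are the
fibres of an $\cR$-algebra $\bH$, which is free over $\cR\otimes k$. Let
$\Delta$ be generated by the diagram automorphisms of $\Phi$ and the
translations by $\Hom(\Lambda/\ZZ\Phi,\CC^\times)\subset T$. This finite
group acts on $\bH$, and acts faithfully on $X$.

For a set $P$ of simple roots, let $H^P_\e$ be the parabolic subalgebra.
Its modules can be twisted by $\bigcap_{\alpha\in P}\ker\alpha\subset T$,
whose identity component we call $T^P$. We use five known results.

\medskip\noindent
\textbf{(F1) Scaling} (\cite[\S5]{Op}, \cite[\S2.1 and Chapter~4]{S1}).
There are functors $V\mapsto V_\e$ from finite dimensional $H^P_1$-modules
to $H^P_\e$-modules, with $V_1=V$. They leave the underlying spaces and
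maps unchanged, and the action is analytic in $\e\in[0,1]$. A weight $r$
becomes $r|r|^{\e-1}$. They commute with unitary twists and with
isomorphisms of based root data. For $\e>0$ they are equivalences, preserve
temperedness and discrete series, and commute with parabolic induction.

Under Lusztig's reduction \cite{L1} at a unitary $u\in T$, they become the
rescaling of the graded Hecke algebra which fixes its finite group algebra.
So the generalized $u$-weight space of $V_0$, as a representation of the
stabilizer of $u$ in $W_P$, is the restriction of the graded Hecke algebra
module attached to $V$.

\medskip
Consider pairs $d=(P,\delta)$, where $\delta$ is a simple tempered
$H_1^P$-module which is discrete series modulo the centre. A morphism
$g\colon(P,\delta)\to(P',\delta')$ consists of $w\in W$ with $wP=P'$, a
unitary $u\in T^{P'}$, and an isomorphism $w(\delta)\cong\delta'\otimes u$.
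It maps $t\in T^P$ to $gt=u\,w(t)$. This groupoid has finitely many
isomorphism classes, and $\Delta$ acts on it. Each automorphism group $G_d$
is a central extension of a finite group by $\CC^\times$. The modules
\[
\pi_\e(d,t)=\Ind_{H^P_\e}^{H_\e}(\delta_\e\otimes t)
\]
are the fibres of an $\bH$-module $\cE_d$, which is free over the factorial
ring $\cR\otimes\cO(T^P)$. A \emph{wall} is a prime of this ring of the
form $\chi-za^\e$, where $\chi$ is a primitive character of $T^P$, $|z|=1$
and $a>0$. Call $t$ \emph{positive} if $|\alpha(t)|\geq1$ for all simple
$\alpha$. Every $(d,t)$ is carried to a positive pair by some morphism.

\medskip\noindent
\textbf{(F2) Intertwining operators} (\cite[\S4.4]{Op},
\cite[\S\S3.1, 3.3]{S1}). Right multiplication by Lusztig's normalized
intertwining elements gives rational $\bH$-isomorphisms $\pi(g)$ from
$\cE_d$ to $g^*\cE_{d'}$, compatible with composition. Their denominators
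come from the numerators of the $c$-functions of roots outside $\ZZ P$, and
so are products of walls. If $t$ and $gt$ are positive and $\e>0$, the
specialization $\pi_\e(g)$ is regular and invertible at $t$.

\medskip\noindent
\textbf{(F3) Langlands classification} (\cite[\S\S2.2, 3.1, 3.3]{S1}).
A \emph{standard module} is $E=\Ind_{H_1^{P'}}^{H_1}(\tau\otimes c)$, where
$\tau$ is simple and tempered, $c=|c|$ is positive, and $P'$ is the set of
simple roots trivial on $c$. It has a unique simple quotient. This gives a
bijection onto $\Irr H_1$, for which the multiplicity matrix is
unitriangular. For positive $t$, the module $\pi_1(d,t)$ is a direct sum of
standard modules with $c=|t|$. The non-zero spaces
\begin{equation}\label{std}
\Hom_{G_{d,t}}(\rho,\pi_1(d,t)),\qquad t\text{ positive},\quad
\rho\in\Irr G_{d,t},
\end{equation}
with $(d,t,\rho)$ taken modulo the groupoid, list the standard modules
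without repetition.

\medskip\noindent
\textbf{(F4) $R$-groups} (\cite{DO}, applied to $H_1^{P'}$). For positive
$t$, the kernel $G^0_{d,t}$ of the action of $G_{d,t}$ on $\pi_1(d,t)$ acts
as a reflection group on the tangent space of $T^P$ at $t$. Every
irreducible representation of $G_{d,t}/G^0_{d,t}$ on which $\CC^\times$
acts tautologically occurs in $\pi_1(d,t)$. For $P=\emptyset$ and
$\delta=1$, the reflection group is generated by the $s_\alpha$ whose
$c$-function has a pole at $t$.

\medskip\noindent
\textbf{(F5) Triangularity} (\cite[Theorem~6.2]{S2}). Take a graded Hecke
algebra with real parameters. Restrict its simple tempered modules with
real central character to the Weyl group. The multiplicity matrix lies in
$\GL_n(\ZZ)$. It is unitriangular for suitable orderings if the root system
has no component of type $F_4$.

\medskip
Since $q(s)>1$, and by the choice of $\Lambda$, the $c$-function of
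$\alpha$ has a pole at every fixed point of $s_\alpha$. So (F4) shows that
the standard modules with $P=\emptyset$ are full principal series, one over
each point of $X$.

For a standard module $E$, put
$E_\e=\Ind_{H^{P'}_\e}^{H_\e}(\tau_\e\otimes c)$. Let $D_x$ be the matrix
$([E_0:L])$, where $E_0$ and $L\in\Irr H_0$ lie over $x$.

\begin{lem}\label{Dx}
The matrix $D_x$ lies in $\GL_n(\ZZ)$. It is unitriangular for suitable
orderings, except perhaps when $\Phi=F_4$ and $x=1$.
\end{lem}
\begin{proof}
Write $x=Wt$ and $t=uc$, with $c=|t|$ positive. Then $W_c=W_{P'}$, and
$W_t$ is the stabilizer of $u$ in $W_{P'}$. The rows are indexed by the
$\tau$ whose central character has unitary part $W_{P'}u$. The columns are
indexed by $\Irr W_t$. The entries are the multiplicities in the
generalized $t$-weight space of $E_0$, which is the generalized $u$-weight
space of $\tau_0$. As $W_t$ is generated by reflections, (F1) identifies
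$D_x$ with the matrix in (F5) for a graded Hecke algebra with Weyl group
$W_t$. A component $F_4$ occurs only in the stated case.
\end{proof}

\section{The algebra $J$}

\begin{lem}\label{lattice}
There are finitely generated $\bH$-stable lattices $\cV_d$ in the generic
fibres of the $\cE_d$ such that $\pi(g)\cV_d=g^*\cV_{d'}$ for all $g$, and
$\cV_d=\cE_d$ near $(t,\e)$ whenever $t$ is positive and $\e>0$. They are
compatible with $\Delta$.
\end{lem}
\begin{proof}
For a wall $p=\chi-za^\e$, the set $Y_p=\{\chi=za\}\subset T^P$ is
connected. Suppose that $t\in Y_p$ and that $t,gt$ are positive. Then
$\pi(g)$ has no pole along $p$. For otherwise $\pi_\e(g)$ would have a pole
along $\{\chi=za^\e\}$ for all but finitely many $\e$. That divisor
contains $t|t|^{\e-1}$, which is positive with positive image, contrary to
(F2).

Choose $g$ which makes some point of $Y_p$ positive, and put
\[
\cL_p=\pi(g)^{-1}(g^*\cE_{d'})_{(p)} .
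\]
The closed sets $\{t\in Y_p:gt\text{ positive}\}$ are finite in number and
cover $Y_p$. If those of $g$ and $g'$ meet, the first paragraph applies to
$g'g^{-1}$ and its inverse, so $g$ and $g'$ give the same $\cL_p$. By
connectedness, $\cL_p$ is independent of $g$.

For primes $p$ which are not walls, put $\cL_p=(\cE_d)_{(p)}$. This
equality also holds for all but finitely many walls. Hence
$\cV_d=\bigcap_p\cL_p$ is a finitely generated lattice. It is $\bH$-stable
and equivariant by construction. If a wall $p$ passes through $(t,\e)$,
with $t$ positive and $\e>0$, then $Y_p$ contains the positive point
$t|t|^{1/\e-1}$. We may then take $g=1$. So $\cV_d=\cE_d$ near $(t,\e)$.
\end{proof}

For $\e>0$ the specialization $\cV_{d,\e}$ is therefore a $G_d$-equivariant
vector bundle on $T^P$. Define
\[
J=\prod_d\End_{\cO(T^P)}(\cV_{d,1})^{G_d},\qquad
M=\prod_d\Hom_{\cO(T^P)}(\cV_{d,1},\cV_d)^{G_d},
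\]
where $d$ runs over the isomorphism classes with $P\ne\emptyset$.
Equivalently, take families indexed by all such $d$ and compatible with all
morphisms. This description shows that $\Delta$ acts on $J$ and $M$. The
$\bH$-$J$-bimodule $M$ is finitely generated over $\cR\otimes J$ and has no
$\cR$-torsion, and $M_1=J$.

The centre $k$ of $\bH$ acts on $M$ through the equivariant homomorphism
\begin{equation}\label{psi}
\psi\colon k\to\cR\otimes Z(J),\qquad
\psi(f)_d(\e,t)=f(r|r|^{\e-1}t),
\end{equation}
where $r$ is a weight of $\delta$. Each $\psi_\e$ makes $J$ a finite type
$k$-algebra.

\begin{lem}\label{vary}
The structures $\psi_1$ and $\psi_0$ are joined by equivariant variations.
\end{lem}
\begin{proof}
The numbers $|\lambda(r)|$, for all $\lambda\in\Lambda$ and all $r$ as
above, generate a free abelian group with a finite basis $a_1,\dots,a_m$.
The functions $\zeta_i=a_i^\e$ are algebraically independent, and $\psi$
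takes values in $Z(J)[\zeta_1^{\pm1},\dots,\zeta_m^{\pm1}]$. Every
specialization of the $\zeta_i$ maps $T^P$ to $X$ through a translate of
$T^P$, so it is of finite type. Change one $\zeta_i$ at a time.
\end{proof}

\begin{lem}\label{J}
The algebra $J$ has global dimension at most $\dim T$. Its simple modules,
restricted to $H_1$, are the standard modules \eqref{std} with
$P\ne\emptyset$, each occurring once. For such a module $E$, let $\bar E$
be $M\otimes_JE$ modulo its $\cR$-torsion. Then $\bar E_0$ and $E_0$ have
the same composition factors.
\end{lem}
\begin{proof}
Let $t$ be positive and $V=\pi_1(d,t)$. The completion of $\cV_{d,1}$ at
$t$ is equivariantly isomorphic to $\widehat\cO_t\otimes V$. So the
completion of $J$ at the orbit of $t$ is
\[
\big(\widehat\cO_t^{\,G^0_{d,t}}\otimes\End V\big)^{G_{d,t}/G^0_{d,t}} .
\]
By (F4) and Chevalley's theorem, $\widehat\cO_t^{\,G^0_{d,t}}$ is regular.
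By (F4) again, the displayed algebra is Morita equivalent to a twisted
crossed product of this regular ring by a finite group. This gives the
first two assertions.

The representation of $G_{d,t}$ on $\pi_\e(d,t)$ is continuous in
$\e\in(0,1]$ by Lemma~\ref{lattice}, so its class is constant. Hence the
completion of $M_\e$ is free of rank one over that of $J$, and
\[
\bar E_\e=M_\e\otimes_JE=\Hom_{G_{d,t}}(\rho,\pi_\e(d,t))\qquad(\e>0).
\]
Write $V=\bigoplus_iE^i$ with $E^i$ standard. By (F1),
$\pi_\e(d,t)\cong\bigoplus_iE^i_\e$. These summands are standard for
$H_\e$, so they are indecomposable. Thus $\bar E_\e$ is the sum of a subset
of them. Some subset occurs for infinitely many $\e$. By analyticity, the
corresponding identity of characters holds on all of $[0,1]$. At $\e=1$,
linear independence of standard characters shows that the subset consists
of a single copy of $E$. Now put $\e=0$.
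\end{proof}

It remains to account for $P=\emptyset$. Induce the index character of the
finite Hecke algebra to $H_\e$. The result is $\cO(T)$ as a $k$-module, so
we get equivariant morphisms
\[
H_\e\to J^\circ:=\End_k\cO(T).
\]
The simple $J^\circ$-modules are the $I_x=\cO(T)/\fm_x\cO(T)$. For generic
$x$, the principal series is the only simple $H_\e$-module over $x$. By
continuity of characters, $I_x$ has the composition factors of the
principal series for every $x$, and
\begin{equation}\label{reg}
[H_\e/\fm_xH_\e]=|W|\,[I_x].
\end{equation}
In particular, by (F1), the row of $D_x$ with $P=\emptyset$ is given by
$I_x$. From (F3) and Lemma~\ref{J} we obtain:

\begin{lem}\label{H1}
With the structure $\psi_1$ on $J$, the morphism $H_1\to J^\circ\times J$
is unitriangular. \qed
\end{lem}

\section{The passage to $q=1$}

In this section $k$ acts on $J$ through $\psi_0$, and on $\cR\otimes J$
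through $\psi$. For $E\in\Irr J$, let $\widetilde\Delta_E$ be a finite
central extension of the stabilizer $\Delta_E$ which acts linearly on $E$.

\begin{lem}\label{syz}
There are an integer $n\geq0$ and an equivariant $H_0$-$J$-bimodule $K$
over $k$, finitely generated and projective over $J$, with the following
property. Put $Q=(\cO(T)\otimes_kJ)\otimes\CC[\Delta]^{n|W|}$. Then for
every $E\in\Irr J$,
\begin{equation}\label{class}
[K\otimes_JE]=[\bar E_0]+[Q\otimes_JE]
\end{equation}
in the Grothendieck group of finite dimensional
$H_0\rtimes\widetilde\Delta_E$-modules.
\end{lem}
\begin{proof}
The free equivariant bimodule on one generator is
\[
\bF=\big(\bH\otimes_{\cR\otimes k}(\cR\otimes J)\big)\otimes\CC[\Delta].
\]
It is free over $\cR\otimes J$, because $\bH$ is free over $\cR\otimes k$.
Choose an exact sequence of equivariant bimodules
\[
0\to\bK\to\bF^{n_{2m-1}}\to\dots\to\bF^{n_0}\to M\to0,
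\qquad 2m\geq\dim T.
\]
Adding copies of $\bF$ to the two leftmost terms, we may assume that
$n=\sum_i(-1)^{i+1}n_i\geq0$. All terms are torsion free over $\cR$, so the
sequence stays exact at every $\e$. By Lemma~\ref{J}, each $\bK_\e$ is
projective over $J$. Put $K=\bK_0$.

The finitely generated $\cR$-module $\bK\otimes_JE$ is free, since
$\mathrm{Tor}_1^J(\bK_\e,E)=0$ for all $\e$. So
\[
0\to\bK\otimes_JE\to\dots\to\bF^{n_0}\otimes_JE
\]
is a complex of free $\cR$-modules of finite rank, with cokernel
$M\otimes_JE$. It is exact at $\e=1$, as $M_1=J$, and hence over the
fraction field of $\cR$. Take traces there and evaluate at $\e=0$:
\[
[K\otimes_JE]=[\bar E_0]+n\,[H_0/\fm_xH_0\otimes E\otimes\CC[\Delta]],
\]
where $E$ lies over $x$. The last term equals $[Q\otimes_JE]$. Indeed, the
two characters agree on $H_0$ by \eqref{reg}, and both vanish on
$H_0\gamma$ when $\gamma$ has non-trivial image in $\Delta$.
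\end{proof}

To turn \eqref{class} into a direct sum decomposition, we first shrink
$H_0$.

\begin{lem}\label{shrink}
There are a finite partition of $X$ into $\Delta$-stable affine
subvarieties $X_i$, and $\Delta$-stable subalgebras $A\subset H_0$ and
$A^i\subset(H_0)_{X_i}$, such that:
\begin{enumerate}
\item both inclusions have identity multiplicity matrices;
\item $A^i$ is separable over $\cO(X_i)$ and contains the image of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose the $X_i$ so that $\cO(T)_{X_i}$ modulo its nilradical
$\mathfrak n_i$ is \'etale over $X_i$. Then
$\cO(T)_{X_i}=O_i\oplus\mathfrak n_i$ for a unique \'etale subalgebra
$O_i$. By uniqueness it is stable under $W$ and $\Delta$. Let
$O'\subset\cO(T)$ be the $k$-subalgebra of functions which map into every
$O_i$.

This is the kernel of a $k$-linear map $\cO(T)\to\bigoplus_i\mathfrak n_i$,
so its formation commutes with the flat base change $k\to\widehat k_x$. An
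idempotent of $(O_i\oplus\mathfrak n_i)\otimes_k\widehat k_x$ lies in
$O_i\otimes_k\widehat k_x$, because idempotents of a commutative ring lift
uniquely modulo a nilpotent ideal. Hence $O'\otimes_k\widehat k_x$ contains
all idempotents of $\cO(T)\otimes_k\widehat k_x$. So $O'$ separates the
points of $T$, and its maximal ideals are exactly these points. Put
$A=O'\rtimes W$ and $A^i=O_i\rtimes W$. Clifford theory gives (1), and (2)
is clear.
\end{proof}

\begin{prop}\label{irred}
The $k$-algebras $H_1$ and $H_0$ are joined by a zigzag of
$\Delta$-equivariant unitriangular morphisms and $\Delta$-equivariant
variations.
\end{prop}
\begin{proof}
By \eqref{class}, $K\otimes_JE\neq0$ for all $E$, so $K$ is a progenerator.
The corner embeddings $J\to\End_J(J\oplus K)\leftarrow\End_J(K)$ are
therefore unitriangular. With Lemmas~\ref{H1} and~\ref{vary}, they join
$H_1$ to
\[
B=J^\circ\times\End_J(K).
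\]
By Lemma~\ref{shrink} it remains to treat $f\colon A\subset H_0\to B$.

Let $S_0$ be non-empty, closed and $\Delta$-stable. Choose a non-empty
$\Delta$-stable affine open $S\subset S_0$ inside some $X_i$. The modules
$K_S$ and $Q_S$ are projective over $J_S$. As $A^i$ is separable and
$\Delta$ is finite, they are projective over
\[
\mathcal D=(A^i_S\otimes_{\cO(S)}J_S^{\rm op})\rtimes\Delta .
\]
Fix a $\Delta$-orbit in $S$. The largest semisimple quotient of $K_S$ over
this orbit is $\bigoplus_E(K\otimes_JE)\otimes E^*$, where $E$ runs over
the simple $J$-modules over the orbit. By Clifford theory it is determined
by the classes of the $K\otimes_JE$ as modules over
$A^i_S\rtimes\widetilde\Delta_E$. The same holds for $Q_S$. By
\eqref{class}, the first quotient maps onto the second. Lift this map to a
$\mathcal D$-linear map $K_S\to Q_S$. By Nakayama's lemma it is onto near
the orbit. After shrinking $S$ we thus have
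\[
K_S\cong K'\oplus Q_S\qquad\text{as $\mathcal D$-modules.}
\]

The algebra $A^i_S$ acts on $Q_S$ through $J_S^\circ$. So the image of
$A_S$ lies in the $\Delta$-stable subalgebra
\[
C=J_S^\circ\times\End_{J_S}(K')\hookrightarrow B_S,\qquad
(a,b)\mapsto(a,\,b\oplus a).
\]
By \eqref{class} and Lemma~\ref{J}, $K'\otimes_JE$ has the composition
factors of $E_0$ over $A$, and in particular is non-zero. The simple
$C$-modules are therefore the $I_x$ and the $K'\otimes_JE$, and the
matrices of $A_S\to C$ are the $D_x$. The inclusion $C\subset B_S$ is
unitriangular, since $K\otimes_JE$ is the sum of $K'\otimes_JE$ and copies
of $I_x$.

If all $D_x$ are unitriangular, then $f$ factors over $S$ and
Lemma~\ref{factor} completes the proof. Otherwise, by Lemma~\ref{Dx},
$\Phi=F_4$, so $\Delta=1$, and only $x=1$ is exceptional. The argument
above with $S=\{x\}$ shows that $D_x(f)$ is a unitriangular matrix times
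$D_x$, so it lies in $\GL_n(\ZZ)$. The image of $A$ in $B/\fm_xB$ is
semisimple by Lemma~\ref{shrink}. Hence Lemma~\ref{point} applies.
\end{proof}

\section{The main result}

We return to the general algebra \eqref{alg}. Its generators are normalized
by $(N_s-q(s)^{1/2})(N_s+q(s)^{-1/2})=0$.

\begin{thm}\label{main}
Let $\cH(q)$ be as in \eqref{alg}, with arbitrary positive parameters. The
Bernstein presentation identifies its centre $k$ with that of $\cH(1)$, and
\[
\cH(q)\asymp\cH(1)
\]
as finite type $k$-algebras.
\end{thm}
\begin{proof}
We apply the first two steps to $\cH(q)$ and $\cH(1)$ simultaneously.

\emph{Step 1.} Replacing $N_s$ by $-N_s$ whenever $q(s)<1$, we may assume
$q\geq1$. Let $W''$ be generated by the simple reflections with $q(s)=1$,
and $W'$ by the conjugates of the others. Then $W'$ is an affine Weyl group
and $H(W_\aff,q)=H(W',q)\rtimes W''$, see \cite[\S2]{Bo}. Absorbing $W''$
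into $\Omega$, we may assume that $q(s)>1$ for all $s$.

\emph{Step 2.} Let $H$ be the tensor product of the algebras of \S4
attached to the irreducible factors of $W_\aff$. Then
$H=H(W_\aff,q)\rtimes\Theta$, where $\Theta$ is the product of the groups
$\Lambda/\ZZ\Phi$. The diagram automorphisms preserving $q$ form a group
$\Theta\rtimes\Gamma$. Here $\Gamma$ is generated by the automorphisms of
the finite Dynkin diagrams of the factors, and the permutations of factors
with the same type and parameters. Write $\vartheta_\omega\gamma_\omega$
for the image of $\omega\in\Omega$. The dual group $\widehat\Theta$ acts on
$H$; put $\Delta=\widehat\Theta\rtimes\Gamma$.

The group $\Omega'=\widehat\Theta\rtimes\Omega$ acts on $H$, with $\omega$
acting as conjugation by $\vartheta_\omega\gamma_\omega$. In
$\cH'=H\rtimes\CC[\Omega',\natural]$, let $e$ be the averaging idempotent
of $\widehat\Theta$. Then $e\cH'e\cong\cH(q)$ and
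$\sum_{\vartheta\in\Theta}\vartheta e\vartheta^{-1}=1$. So $\cH'$ is Morita
equivalent to $\cH(q)$. The elements $\vartheta_\omega^{-1}z\omega$, for
$z\in\widehat\Theta$, multiply according to $\Omega'$ up to scalars, and
act on $H$ as $z\gamma_\omega$. Hence
\[
\cH'=H\rtimes\CC[\Omega',\natural'],
\]
where $\Omega'$ now acts through $\Delta$, and $\natural'$ is the same for
$q$ and for $1$.

\emph{Step 3.} Let $k_0=Z(H)$ and $\Omega_0=\ker(\Omega'\to\Delta)$. Since
$\Delta$ acts faithfully on the domain $k_0$, the centre of $\cH'$ is
\[
k=(k_0\otimes\CC[\Omega_0,\natural'])^{\Omega'}
\]
in both cases. By hypothesis, $\Omega_0$ contains a lattice $\Lambda_0$,
normal and of finite index in $\Omega'$, on which $\natural'$ is a
coboundary. For any $\Delta$-equivariant finite type $k_0$-algebra $A$, the
algebra $A\rtimes\CC[\Omega',\natural']$ is finite over
$(k_0\otimes\CC[\Lambda_0])^{\Omega'}$, and so is a finite type
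$k$-algebra. The ring $k$ is finitely generated, and it is reduced because
$\cH(1)$ is semiprime.

Apply Proposition~\ref{irred} to the factors of $H$. Treat one isomorphism
class of factors at a time, performing each move on all factors of that
class at once. By Lemma~\ref{cross}, this gives a $\Delta$-equivariant
zigzag of the same kind from $H$ to its specialization at $q=1$. Now form
crossed products with $\CC[\Omega',\natural']$. Equivariant variations of
the $k_0$-structure become variations of the $k$-structure. The morphisms
stay unitriangular by Lemma~\ref{cross}, and Lemma~\ref{filt} completes the
proof.
\end{proof}

Let $\cH^\fs$ be a unital algebra whose module category is the Bernstein
block of $\fs$. It is of finite type over the Bernstein centre, and unique
up to Morita equivalence.

\begin{thm}\label{padic}
If $\cG$ is quasi-split and $\fs$ is in the principal series, then
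\[
\cH^\fs\asymp\cO(T^\fs)\rtimes W^\fs .
\]
In each of the following cases $\cH^\fs$ can be taken of the form
\eqref{alg}, and then $\cH^\fs\asymp\CC[W_\aff\rtimes\Omega,\natural]$:
\begin{enumerate}
\item $\fs$ has depth zero;
\item $\cG$ splits over a tamely ramified extension, and $p$ is odd and
prime to the order of the absolute Weyl group;
\item $\cG$ is a symplectic or special orthogonal group.
\end{enumerate}
\end{thm}
\begin{proof}
For the principal series we use \cite[Theorem~1.1 and \S2]{S4}. One can
take $\cH^\fs=\cH^\circ\rtimes\Gamma_\fs$, where $\cH^\circ$ is an affine
Hecke algebra with torus $T^\fs$. At $q=1$ this becomes
$\cO(T^\fs)\rtimes W^\fs$. An element of $\Gamma_\fs$ acts by an
automorphism of the based root datum, followed by translation by a point of
$T^\fs$ fixed by the Weyl group of $\cH^\circ$. The translation multiplies
the $N_w$ by a character of the extended affine Weyl group. By the
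quadratic relation, this character is trivial on every $s$ with
$q(s)\neq1$, hence on the group $W'$ of Step~1. So $\cH^\fs$ has the form
\eqref{alg} with affine Weyl group $W'$.

In (1) the presentation \eqref{alg} is given by \cite{Mo,AFMO1}, in (2) by
\cite{AFMO2}, and in (3) by \cite{He}. In these presentations $\Omega$ is
finitely generated and virtually abelian. As $\cH^\fs$ is finite over its
centre, the commutator pairing of $\natural$ on a lattice in $\Omega$ has
finite order. So $\natural$ is a coboundary on a sublattice of finite
index, and Theorem~\ref{main} applies.
\end{proof}

\section{Correcting cocharacters}

The bijection induced by Proposition~\ref{irred} can be read off from its
proof. When the $D_x$ are unitriangular, it matches the simple quotient of
a standard module $E$ with the diagonal factor of $E_0$. It is then
independent of all choices. This is the rule by which \cite[\S9]{ABP}
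matches real tempered modules with Springer representations.

Consider a principal series block, and let $\lambda$ be a character of
$T^\fs$. It acts on the apartment of $W'$ by a translation $\bar\lambda$.
In Step~2 the Bernstein element $\theta_\lambda$ becomes
$\theta_{\bar\lambda}$ times an element of $\CC[\Omega_0,\natural']$ which
does not depend on $q$. So our identification of centres is the identity of
$\cO(T^\fs)^{W^\fs}$. The morphisms in the zigzag preserve central
characters. By \eqref{psi}, the variations move a central character from
$W^\fs t$ to $W^\fs c_dt$, for a suitable representative $t$, where
\[
c_d(\lambda)=|\bar\lambda(r)| .
\]
Thus the finitely many elements $c_d$, attached to the factors of $J$, play
the role of the values at $\sqrt q$ of the correcting cocharacters of
\cite[\S11]{ABP}.

\section{An example}

We exhibit an Iwahori block for which no bijection
$\nu\colon T\q W\to(T\q W)_2$ over $T/W$ is continuous from the Zariski
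topology to the Jacobson topology. So \cite[Lemma~3.1]{ABP}, which is not
needed for the main theorem of that paper, fails in general.

Embed $\Gamma=\mathbb F_2^4$ in $W=\{\pm1\}^{15}$ by its fifteen
non-trivial characters $\lambda$. Take the split group with dual
$\mathrm{SL}_2(\CC)^{15}/\Gamma$. Then $W$ acts on
$T=(\CC^\times)^{15}/\Gamma$ by inverting coordinates, and
$t_0=(i,\dots,i)$ has stabilizer $\Gamma$. For a subgroup
$\Gamma'\subset\Gamma$, set $t_\lambda=i$ whenever
$\lambda|_{\Gamma'}\neq1$, and leave the other coordinates free. This gives
an irreducible subvariety $Y\ni t_0$ with generic stabilizer $\Gamma'$.

Suppose that $\nu$ is continuous, and write $\nu(a,t_0)=(t_0,\chi_a)$. On a
dense subset of $Y$, the map $\nu$ is given by a single bijection
$a\mapsto\chi'_a$ from $\Gamma'$ to its dual. By continuity $\chi_a$ occurs
in $\Ind_{\Gamma'}^\Gamma\chi'_a$. So for every $\Gamma'$, the characters
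$\chi_a|_{\Gamma'}$ with $a\in\Gamma'$ are distinct.

Define a $15\times15$ matrix $m$ over $\mathbb F_2$ by
$(\chi_a\chi_0^{-1})(b)=(-1)^{m(a,b)}$ for $a,b\ne0$. Its rank is at most
$4$. The subgroups of order $2$ give $m(a,a)=1$. Those of order $4$ show
that $m(a,b)$ and $m(b,a)$ are not both $1$ when $a\ne b$. Each row has
seven off-diagonal entries equal to $1$, and $15\cdot7=\binom{15}2$. Hence
$m+m^{\rm t}$ is the all-ones matrix minus the identity. Its rank is at
least $14$ and at most $8$, a contradiction.

\end{document}
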